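\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
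\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\Lie}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}

\begin{document}

\title{Quillen metrics on hyperk\"ahler manifolds and a Kronecker limit formula for polarized K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the Quillen metric attached to the powers of the polarization of a K3 surface, when the surface carries its Ricci-flat metric. In every degree the answer is the regularized theta lift of the Rankin--Cohen bracket of $\eta^{-24}$ with a mock modular form of weight $3/2$. We first show that the Bott--Chern classes of the Ricci-flat metrics on a compact hyperk\"ahler manifold with $b_2\ge7$ satisfy linear equations on certain hyperbolic three-manifolds. We then determine their singularities in terms of flops, which gives the curvature of the Quillen metric in every dimension. Finally, for K3 surfaces, we integrate this curvature.
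\end{abstract}

\section{Introduction}

Kronecker's limit formula expresses the regularized determinant of the Laplacian of a flat elliptic curve through the Dedekind function $\eta$. Since the work of Ray and Singer \cite{RS} it has been read as the computation of a Quillen metric on the determinant of the cohomology. In higher dimensions this metrized line is the first piece of the direct image of a hermitian vector bundle, and its formal properties are well understood. Bismut, Gillet and Soul\'e \cite{BGS} found its curvature and its dependence on the metrics. Burgos Gil, Freixas i Montplet and Li\c tcanu \cite{BFL1}, \cite{BFL2} extended the theory of direct images to all projective morphisms.

These theorems convert a question about spectra into a question about characteristic forms and Bott--Chern classes. To answer the latter one usually has to know the metric, and canonical metrics are seldom known. Thus closed formulas have been found mainly in two situations. Either the metric is explicit, as on a locally symmetric space, or one takes a combination of torsions from which the metric can be eliminated. The second situation covers K3 surfaces with an involution \cite{Yo} and the BCOV invariant \cite{FLY}, \cite{EFM}.

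A polarized K3 surface $(X,L)$ with its Ricci-flat metric is in neither situation. The problem of finding a Kronecker limit formula for it was raised by Jorgenson and Todorov \cite{JT}, who expected the norm of a holomorphic automorphic form. We use none of their assertions. The aim of this paper is to prove such a formula for the determinant of the cohomology of the powers of $L$.

We now describe the result. Let $L^2=2d$, and give $L$ a metric whose first Chern form is the Ricci-flat K\"ahler form. This metric is unique up to a scalar. Let $\lambda_a=\bigotimes_k\det R\Gamma(X,L^k)^{a_k}$ be any product whose Quillen metric does not depend on that scalar. We prove that a power of $\lambda_a$, twisted by an explicit power of the Hodge bundle, has a meromorphic section $\sigma$ on the moduli space with
\begin{displaymath}
\log\|\sigma\|^2=-Nb\int^{\mathrm{reg}}\Big\langle\Theta(\tau,z),\frac{E_2\cG-8\cG'}{\eta^{24}}\Big\rangle\,d\mu(\tau),
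\qquad b=\frac d{12}\sum_ka_kk^3
\end{displaymath}
(Theorem \ref{thm:main}). Here $N$ is the power, $\Theta$ is the Siegel theta function of signature $(2,19)$, and $\cG$ is a completed mock modular form of weight $3/2$. For $d=1$ one can take for $\cG$ the generating series of Hurwitz class numbers. The divisor of $\sigma$ is an explicit sum of Noether--Lefschetz divisors, and it determines $\sigma$ up to a constant.

Our second result holds for every compact irreducible hyperk\"ahler manifold with $b_2\ge7$, a condition met by all known examples. We express the curvature of the Quillen metric along a dense set of compact Shimura curves as a convergent Poincar\'e series (Theorem \ref{thm:curv}). Its coefficients are the amounts by which Chern numbers change under flops. These restrictions determine the curvature form.

Three limitations should be noted. We do not evaluate the constant left free by the divisor of $\sigma$. We do not separate the analytic torsion from the $L^2$ factor of the Quillen metric. In dimension greater than two we compute only the curvature.

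The starting idea comes from physics. Kiritsis, Obers and Pioline \cite{KOP} and Lin, Shao, Wang and Yin \cite{LSWY} argue that certain couplings of string theory on K3 are theta lifts of $\eta^{-24}$, and the latter authors derive linear differential equations for them from supersymmetry. Those arguments are not mathematical proofs and do not concern Quillen metrics. We obtain linear equations from the fact that a characteristic form depends polynomially on the class of $L$. The resulting structure is an abelian version, with singularities, of Atiyah's hyperbolic monopoles \cite{At}. No estimate for degenerating Ricci-flat metrics is needed. The computations with theta integrals follow the methods of Borcherds \cite{Bo} and Bruinier--Funke \cite{BF}.

The sections are arranged as follows.

In Section \ref{sec:hyp} we single out compact hyperbolic three-manifolds that parametrize hyperk\"ahler metrics outside finitely many points. In Section \ref{sec:forms} we extend the curvature of the Quillen metric to a closed form on each of them, and we show that it is polynomial in the polarization (Proposition \ref{prop:poly}). In Section \ref{sec:mono} we deduce that this form is built from eigenfunctions of the Laplacian (Theorem \ref{thm:mono}).

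Section \ref{sec:flop} shows that these eigenfunctions have simple poles and gives the curvature formula. In Section \ref{sec:theta} we specialize to K3 surfaces, prove the limit formula, and write it out for double planes (Example \ref{exm:sextic}).

\section{Hyperk\"ahler metrics and hyperbolic three-manifolds}\label{sec:hyp}

In this section we introduce the families of metrics on which all our computations take place.

Let $M$ be a compact simply connected manifold of dimension $4n$ that carries metrics of holonomy $\Sp(n)$, and assume $b_2\ge7$. Let $\Lambda=H^2(M,\ZZ)$ and let $q(v)=(v,v)$ be the Beauville--Bogomolov form, of signature $(3,b_2-3)$. For a K3 surface it is the intersection form. A vector $v$ is \emph{positive} if $q(v)>0$.

We scale the metrics so that their K\"ahler classes have $q=1$; this fixes the volume. The K\"ahler classes of a metric then form the unit sphere of a positive three-plane $P\subset\Lambda_\RR$, and each of them belongs to one complex structure. Let $\cT$ be a connected component of the space of these metrics modulo isotopy. We use three known facts.
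\begin{enumerate}
\item The plane $P$ identifies $\cT$ with the open set of positive three-planes that are orthogonal to no primitive MBM class \cite[\S4]{AV1}. These are certain negative vectors of $\Lambda$, which we call \emph{roots}. For a K3 surface they are the vectors with $q=-2$.
\item The form $q$ is bounded on the set of roots \cite[Thm.~3.17]{AV2}.
\item The diffeomorphisms that preserve $\cT$ induce a subgroup of finite index of $\mathrm O(\Lambda)$ \cite{Ve}.
\end{enumerate}
By the local Torelli theorem and Yau's theorem, the metric can locally be chosen to depend smoothly on $P$.

For a positive $v$, let $\cD_v$ be the period domain of positive planes $z\subset v^\perp$. Let $\cD_v^\circ$ be the open subset where $\RR v\oplus z\in\cT$. If $v\in\Lambda$, it parametrizes manifolds with an ample line bundle of class $v$.

\begin{definition}
A subspace $U\subset\Lambda_\QQ$ is \emph{admissible} if it has signature $(3,1)$, has no nonzero isotropic vector, and is orthogonal to no root.
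\end{definition}

Fix an admissible $U$. Let $\HH$ be one sheet of $\{x\in U_\RR\mid q(x)=-1\}$. It is a hyperbolic three-space, with tangent spaces $P_x=x^\perp\cap U_\RR$. We call $p\in\HH$ a \emph{pole} if $P_p\notin\cT$, and we denote by $\HH^\circ$ the complement of the poles. Thus $p$ is a pole when the projection $\delta_U$ of some root $\delta$ lies on $\RR p$. These projections belong to a lattice and satisfy $q(\delta)\le q(\delta_U)<0$, so the poles form a discrete set. By (3), a torsion-free arithmetic subgroup $\Gamma_U\subset\SO_0(U_\RR)$ is induced by diffeomorphisms that preserve $\cT$. Since $U$ is anisotropic, $\Gamma_U\backslash\HH$ is compact.

For $v\in U_\RR$ put $s=(v,x)$, and let $w=v+sx$ be the projection of $v$ to $P_x$. On $\HH$ we have
\begin{equation}\label{eq:sw}
\nabla s=w,\qquad\nabla w=s\cdot\mathrm{id},\qquad|w|^2=q(v)+s^2 .
\end{equation}
Assume that $v$ is positive. Then $D=D_{U,v}=\{s=0\}$ is a hyperbolic plane, and $s=q(v)^{1/2}\sinh t$, where $t$ is the signed distance to $D$. We write $\HH=D\times\RR$, with coordinates $(z,t)$ and metric $dt^2+\cosh^2t\,g_D$. The unit vector $\kappa=w/|w|$ satisfies
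\begin{displaymath}
\partial_tx=\kappa,\qquad\partial_t\kappa=x,\qquad v=|w|\kappa-sx .
\end{displaymath}
For $x\in\HH^\circ$, let $I_{x,v}$ be the complex structure with K\"ahler class $\kappa$. Its period is the plane $P_x\cap v^\perp$, which does not depend on $t$. In this way $D$ becomes a holomorphic disc in $\cD_v$. We denote its hyperbolic area form by $dA$ and orient $\HH$ by $dt\wedge dA$. The positive vectors form a connected set, so this orientation does not depend on $v$.

For an odd integer $j$ and $m=2,4,\dots,j+1$ we put
\begin{equation}\label{eq:Z}
Z_m=Z_m(v,x)=q(v)^{j/2}\,\frac{\sinh mt}{\cosh t}.
\end{equation}
These functions form a basis of the polynomials in $s$ and $q(v)$ that are homogeneous of degree $j$ in $v$. Let $\Delta=\dv\nabla$. For every holomorphic function $\chi$ of $z$,
\begin{equation}\label{eq:eigen}
\Delta(\chi Z_m)=(m^2-1)\chi Z_m .
\end{equation}

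\begin{lemma}\label{lem:dense}
Let $v\in\Lambda$ be positive.
\begin{enumerate}
\item Let $z\in\cD_v^\circ$ and let $x\ne0$ be a real vector orthogonal to $v$ and $z$. Then $\RR v\oplus z\oplus\RR x$ is a limit of admissible subspaces containing $v$.
\item A closed $(1,1)$-form on an open subset of $\cD^\circ_v$ that vanishes on all the discs $D_{U,v}$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
The form $q(v)\langle1,1,1,-7\rangle$ is anisotropic. By Hasse--Minkowski, $q(v)\langle1,1,-7\rangle$ embeds in $v^\perp$, because the codimension is at least three. This gives one anisotropic $U$ containing $v$. Its translates under $\SO(v^\perp)(\QQ)$ are dense among the real subspaces of signature $(3,1)$ that contain $v$. Those close to the given subspace contain a plane of $\cT$, hence are admissible. This proves (1).

The tangent space of $\cD_v$ at $z$ is a complex line tensored with the real space $(\RR v\oplus z)^\perp$. By (1), the form $\beta$ in (2) vanishes on the real directions. So, in a real frame, $\beta_{k\bar l}$ is skew in $k,l$, and the Levi-Civita connection preserves this condition. Since $\beta$ is closed, $\nabla_i\beta_{k\bar l}$ is also symmetric in $i,k$. Hence it vanishes, and so does $\nabla_{\bar\imath}\beta_{k\bar l}$. A parallel $(1,1)$-form on the irreducible domain $\cD_v$ is a multiple of the K\"ahler form, which is symmetric. Therefore $\beta=0$.
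\end{proof}

\section{Characteristic forms of the Ricci-flat metrics}\label{sec:forms}

The purpose of this section is to compare the families of complex structures that different vectors $v$ define on the same family of metrics. We write $d^c=\frac i{4\pi}(\bar\partial-\partial)$.

For a bundle $T$ of rank $2n$ with a connection, let $\tau_i(T)$ be the part of degree $2i$ of the Todd form of the trace-free part of the curvature. Put $\chi_i(v)=\int_Mv^i\Td(M)/i!$, so that $\chi_0=n+1$. For $j$ odd, $3\le j\le2n+1$, and a closed two-form $c$ of class $v$ on the fibers of a family, put
\begin{equation}\label{eq:phi}
\varphi_j(c,T)=\frac{c^j}{j!}\,\tau_{2n+1-j}(T)-\frac{\chi_{j-1}(v)}{n+1}\,c\,\tau_{2n}(T).
\end{equation}
The second term is chosen so that
\begin{equation}\label{eq:norm}
\int_M\frac{\partial\varphi_j}{\partial c}=0 .
\end{equation}
Hence the fiber integral of $\varphi_j$ does not change if we add to $c$ a form coming from the base.

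\medskip
\noindent\textbf{Quillen metrics.} Let $v\in\Lambda$ be positive, and let $\pi\colon\cX\to S$ be the family over a small open set $S\subset\cD_v^\circ$. Let $L$ be a line bundle of class $v$, with a metric whose first Chern form $c$ is harmonic on the fibers. Give $T=T_{\cX/S}$ the Ricci-flat metrics, and give $\cK=\pi_*\Omega^2_{\cX/S}$ the metric $\|\Omega\|^2=(\Omega,\bar\Omega)$. By \eqref{eq:norm},
\begin{displaymath}
\gamma_j=\pi_*\varphi_j(c,T)
\end{displaymath}
is a well defined closed $(1,1)$-form on $\cD_v^\circ$.

The line $\lambda(L^k)=\det R\pi_*L^k$ carries the Quillen metric
\begin{displaymath}
\|\cdot\|_Q^2=e^{\mathrm T(L^k)}\|\cdot\|_{L^2}^2,\qquad\mathrm T(L^k)=\sum_i(-1)^{i+1}i\,\zeta_i'(0),
\end{displaymath}
where $\zeta_i$ is the zeta function of the Laplacian on $(0,i)$-forms with values in $L^k$. Scaling all the K\"ahler metrics by one constant multiplies it by a constant.

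\begin{definition}
A finite sequence of integers $a=(a_k)$ is \emph{balanced} if $\sum a_kk\chi(L^k)=0$. We then put $\lambda_a=\bigotimes\lambda(L^k)^{a_k}$.
\end{definition}

This is exactly the condition for the metrized line $\lambda_a$ to be unchanged when $L$ is twisted by a metrized line bundle on $S$.

The curvature theorem \cite[I, Thm.~0.1]{BGS} says that $c_1(\lambda(L^k))$ is the part of degree two of $\pi_*(e^{kc}\Td(T))$. The symplectic form gives an isometry $T\cong T^\vee\otimes\cK^{-1}$, up to a constant. So the trace-free curvature of $T$ is symplectic, the forms $\tau_i$ vanish for $i$ odd, and $c_1(T)=-n\,c_1(\cK)$. Modulo $c_1(\cK)^2$ we get $\Td(T)=(1-\frac n2c_1(\cK))\sum\tau_i$. Therefore
\begin{equation}\label{eq:BGS}
c_1(\lambda_a)=\sum_j\Big(\sum_ka_kk^j\Big)\gamma_j-\frac n2\Big(\sum_ka_k\chi(L^k)\Big)c_1(\cK).
\end{equation}

\medskip
\noindent\textbf{Variation of the K\"ahler class.} Let $U$ be admissible and let $v\in\Lambda\cap U$ be positive. By Kuranishi's theorem and the local Torelli theorem, the family $(M,I_{x,v})$ is, locally on $\HH^\circ$, the product of a holomorphic family $\cX\to S\subset D$ with an interval in $t$. The bundles $L$ and $T$ on $\cX$ now have harmonic, respectively Ricci-flat, metrics that depend on $t$.

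For a holomorphic bundle with metrics $h_t$ put $B=h^{-1}\partial_th$. We extend the Chern connections to a unitary connection by $\nabla_{\partial_t}=\partial_t+\frac12B$. Its curvature is $R_t+\frac12dt\wedge(\partial_h-\bar\partial)B$. With these connections on $L$ and $T$, the fiber integral of $\varphi_j$ is a closed two-form
\begin{equation}\label{eq:C}
C(v)=C_t-dt\wedge d^c\Phi(v)
\end{equation}
on $\HH^\circ$. Here $C_t$ is a $(1,1)$-form in $z$, with $C_0=\gamma_j|_D$. The function $\Phi(v)$ is the integral over $M$ of the derivative of $\varphi_j$, as a polynomial in $\frac i{2\pi}R$, in the direction $(B_L,B_T)$. By \eqref{eq:norm}, neither $C$ nor $\Phi$ depends on the scaling of the metric of $L$.

The integral of $\Phi\,dt$ over an interval is the integral over $M$ of the Bott--Chern class of $\varphi_j$ for the metrics at the two ends \cite[I, \S1]{BGS}. The anomaly formula \cite[I, Thms.~0.2 and 0.3]{BGS} says that $\partial_t\log\|\cdot\|_Q^2$ is obtained like $\Phi$, with $\ch(L^k)\Td(T)$ in place of $\varphi_j$.

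\begin{lemma}\label{lem:conn}
Consider the family of metrics $g_x$ on $M\times V$, where $V\subset\HH^\circ$ is a small ball.
\begin{enumerate}
\item The trace-free curvature of $T$ is the curvature $R^E$ of a locally defined bundle with connection $E$ that does not depend on $v$.
\item There are closed two-forms $\widetilde\alpha_v$, linear in $v\in U_\RR$, such that the first Chern form of $L$ differs from $\widetilde\alpha_v$ by a form on $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\xi$ lifts a vector field on $V$, the Lie derivative $\Lie_\xi$ acts on tensors along the fibers. There is at most one horizontal distribution for which all the tensors $\Lie_\xi g$ are divergence free. Indeed, the difference of two such lifts is a Killing field, hence zero. Such a distribution defines a metric connection $\nabla$ on the vertical tangent bundle. It is the Levi-Civita connection along the fibers, and
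\begin{displaymath}
\nabla_\xi Y=[\xi,Y]+\tfrac12(\Lie_\xi g)^\sharp Y
\end{displaymath}
for horizontal $\xi$. These objects depend only on the Riemannian metrics.

Fix $v$. Let $\omega$ be the K\"ahler form of $I=I_{x,v}$, and let $\alpha$ and $\alpha_v=|w|\omega-s\alpha$ be the harmonic forms of classes $x$ and $v$. For each $t$, let $\xi$ be the lift of $\partial_z$ to $\cX$, of type $(1,0)$, whose Kodaira--Spencer form $\mu=\bar\partial\xi|_M$ is harmonic. We claim that $\partial_t$, $\xi$ and $\bar\xi$ span the distribution above.

The Ricci-flat volume form does not depend on $t$. So $\partial_t\omega$ is a closed primitive $(1,1)$-form. It is therefore harmonic and equal to $\alpha$. Thus $\partial_tg=\alpha(\cdot,I\cdot)$ is divergence free.

On a Ricci-flat K\"ahler manifold, contractions with parallel tensors and the decomposition of $\mu$ into symmetric and skew parts preserve harmonicity \cite[Ch.~12]{Be}. Let $\Omega^n$ be a relative holomorphic volume form. The form $\Lie_\xi\Omega^n$ is closed on the fibers. Its part of type $(2n-1,1)$ is the contraction with $\mu$, which is harmonic. So its part of type $(2n,0)$ is a constant multiple of $\Omega^n$. Since the total volume is fixed, it follows that $\Lie_\xi\omega^{2n}=0$.

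The closed form $\Lie_\xi\omega$ has components of types $(1,1)$ and $(0,2)$. The second is a multiple of the skew part of $\mu$; it is harmonic, hence parallel. The first is then closed and primitive, hence harmonic, and it represents the $(1,1)$-part of $\partial_z\kappa\in U_\CC$. This part is zero, because $(\partial_z\kappa,\kappa)=0$ and $(\partial_z\kappa,x)=-(\kappa,\partial_zx)=0$. Consequently $\Lie_\xi g$ has no hermitian part and is a multiple of the symmetric part of $\mu$. It is divergence free, and the claim follows.

We now prove (1). The projection of $\nabla$ to $T=T^{1,0}$ is the extended Chern connection. Along the fibers and along $\partial_t$ this is clear. Along $\bar\xi$ both connections send $Y$ to $[\bar\xi,Y]^{1,0}$, because $\Lie_{\bar\xi}g$ has no hermitian part. Along $\xi$ they agree because both are unitary.

Moreover $\nabla_{\partial_t}\omega=0$, and $\nabla_\xi\omega=\Lie_\xi\omega$ is parallel on each fiber. As $v$ varies, the forms $\omega$ span the parallel two-forms. Hence $\nabla$ preserves the quaternionic structure. Locally, the complexified vertical tangent bundle is therefore a tensor product $E\otimes E'$ of an $\Sp(n)$-bundle and an $\Sp(1)$-bundle with connections, and $T=E\otimes N$ for a line $N\subset E'$. This gives (1).

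For (2), let $c$ be the first Chern form of $L$. Its contractions with horizontal vectors are coclosed on the fibers. For $\iota_{\partial_t}c=-d^cB_L$ this is a K\"ahler identity. The form $\beta=\iota_\xi c|_M$ has type $(0,1)$ and satisfies $d\beta=\Lie_\xi\alpha_v$. Applying $\Lie_\xi$ to $\alpha_v\wedge\omega^{2n-1}=|w|\,\omega^{2n}$ gives $d\beta\wedge\omega^{2n-1}=0$, which means that $\beta$ is coclosed.

Two closed extensions of $\alpha_v$ with this property differ by a form on $V$. In fact, the contractions of their difference with horizontal vectors are closed and coclosed on $M$, hence zero. It remains to define $\widetilde\alpha_v$ as $c$ for a basis of positive integral vectors, and to extend by linearity.
\end{proof}

\begin{proposition}\label{prop:poly}
The form $C(v)$ and the function $\Phi(v)$ extend to $\Gamma_U$-equivariant homogeneous polynomials of degree $j$ in $v\in U_\RR$. Moreover:
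\begin{enumerate}
\item $\Phi=\sum_mZ_mF_m$, with $\Gamma_U$-invariant smooth functions $F_m$ on $\HH^\circ$;
\item if $W(v)$ is the vector field with $C=\frac1{4\pi}\iota_W\vol$, then $\dv W=0$ and $(W-\nabla\Phi)\times w=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Equivariance holds because the constructions are intrinsic. By Lemma \ref{lem:conn} and \eqref{eq:norm}, $C(v)$ is the fiber integral of $\varphi_j(\widetilde\alpha_v,E)$, which is polynomial.

The class $x$ is orthogonal to $P_x$, so $\alpha$ has type $(1,1)$ for all the complex structures of $g_x$. It thus corresponds to an endomorphism $\alpha^E$ of $E$, and $B_T$ is a fixed multiple of $\alpha^E$. Next, $\partial_t\alpha_v=-dd^cB_L$ on the fibers, and the trace of $\alpha_v$ with respect to $\omega$ is constant on $M$. Differentiating this trace in $t$ shows that the Laplacian of $B_L$ is a fixed multiple of $\langle\alpha,\alpha_v\rangle=-s|\alpha|^2$, plus a constant. Hence $B_L=su_x+\text{constant}$, with a function $u_x$ on $M$ independent of $v$. The constant does not contribute, by \eqref{eq:norm}.

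So $\Phi$ is the integral of a polynomial in $\alpha_v$, $su_x$, $R^E$ and $\alpha^E$, and it is polynomial in $v$. The group $\Sp(1)$ acts on each tangent space of $M$. It fixes $\alpha$, $R^E$, $\alpha^E$ and the volume form, and it rotates $w$. Hence $\Phi$, like $\chi_{j-1}(v)$, is a polynomial in $s$ and $|w|^2$. This gives (1).

On a surface $d^c=\frac1{4\pi}*d$. So \eqref{eq:C} says that $W$ and $\nabla\Phi$ have the same component orthogonal to $\partial_t$. This proves (2) for positive integral $v$, hence for all $v$.
\end{proof}

\section{The monopole equation}\label{sec:mono}

For a single $v$, Proposition \ref{prop:poly} puts no condition on the function $\Phi(v)$. We now show that the polynomial dependence on $v$ forces a differential equation.

\begin{theorem}\label{thm:mono}
There are constants $c_m$ such that the functions $G_m=F_m+c_m$ satisfy
\begin{displaymath}
\Delta G_m=(m^2-1)G_m,\qquad W=\sum_m(Z_m\nabla G_m-G_m\nabla Z_m)
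\end{displaymath}
on $\HH^\circ$.
\end{theorem}
\begin{proof}
Put $W_0=\sum(Z_m\nabla F_m-F_m\nabla Z_m)$. Since $\nabla Z_m=(\partial_sZ_m)w$, we have $(W-W_0)\times w=0$. This is an identity of polynomials in the independent variables $(w,s)\in P_x\oplus\RR$. Hence $W=W_0+\psi w$, where $\psi$ is an equivariant polynomial of degree $j-1$ in $v$. Taking divergences and using \eqref{eq:sw} and \eqref{eq:eigen}, we obtain
\begin{equation}\label{eq:psi}
w\cdot\nabla\psi+3s\psi=-\sum_mZ_m\,(\Delta-m^2+1)F_m .
\end{equation}

Expand $\psi=\sum s^a|w|^{2b}Y_{a,b,k}(w)$, where $Y_{a,b,k}$ is a $\Gamma_U$-invariant field of trace-free symmetric $k$-tensors on $\HH^\circ$. Let $k$ be the largest rank that occurs. By \eqref{eq:sw}, differentiating $s$ or $w$ along $w$ does not change the rank of a term. So the part of rank $k+1$ of the left side of \eqref{eq:psi} is
\begin{displaymath}
\sum_{a,b}s^a|w|^{2b}(\nabla Y_{a,b,k})_0(w),
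\end{displaymath}
where the index $0$ denotes the symmetric trace-free part. The right side has rank zero. Hence each $Y_{a,b,k}$ is a conformal Killing tensor.

The conformal Killing equation is conformally invariant, and its solutions of rank $k$ on a connected open subset of $\RR^3$ are polynomials of bounded degree \cite{Ea}. Thus $Y_{a,b,k}$ extends to $\HH$ and lies in a finite-dimensional representation of $\SO_0(3,1)$. By the Borel density theorem it is invariant under this group. Its value at a point is then invariant under $\SO(3)$. Therefore $k=0$, and the coefficients of $\psi$ are constant.

We can now write $\psi=-\sum c_m\partial_sZ_m$, which gives the formula for $W$. The equation $\dv W=0$ becomes $\sum Z_m(\Delta-m^2+1)G_m=0$, and the $Z_m$ are linearly independent polynomials in $v$.
\end{proof}

\section{Flops and the curvature of the Quillen metric}\label{sec:flop}

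In this section we find the singularities of the functions $G_m$. We never let the metric degenerate. Instead we compare the two smooth holomorphic families that pass on either side of a pole.

Let $p$ be a pole and let $v\in\Lambda\cap U$ be positive. Choose the coordinate $z$ so that $p=(0,t_p)$, and put $t_\pm=t_p\pm\varepsilon$. The metrics at $t=t_\pm$ live on two holomorphic families $\cX_\pm$ over a small disc $S$, with bundles $L_\pm$ and $T_\pm$.

\begin{lemma}\label{lem:log}
There is a constant $A$ such that the function
\begin{displaymath}
F(z)=\int_{t_-}^{t_+}\Phi(v)(z,t)\,dt,\qquad z\ne0,
\end{displaymath}
differs from $A\log|z|^2$ by a smooth function on $S$.
\end{lemma}
\begin{proof}
Since $C$ is closed, $dd^cF=C_{t_-}-C_{t_+}$, and this form is smooth on $S$. So it is enough to show that $F=O(\log|z|)$. For this we may make a base change $z=\zeta^e$.

For $z\ne0$ the complex structure is constant along $\{z\}\times[t_-,t_+]$. Hence the fibers of $\cX_-$ and $\cX_+$ are isomorphic, compatibly with the markings of $H^2$. By the local Torelli theorem such an isomorphism deforms uniquely to nearby $z$. Its graph therefore lies on a one-dimensional irreducible component of the relative cycle space of $\cX_-\times_S\cX_+$. The volumes of the cycles in this component are determined by cohomology and are bounded. By Bishop's theorem the component is proper over $S$ (see \cite{Fu}), so it has a point above $0$.

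After a base change we obtain a bimeromorphic map $\cX_-\dashrightarrow\cX_+$ that is a marked isomorphism outside the central fibers. Let $\mathcal Y$ be a resolution of its graph. On $\mathcal Y$ there are meromorphic maps $T_-\dashrightarrow T_+$ and $L_-\dashrightarrow L_+$ that are isomorphisms outside the central fiber. The first is the differential. The second is a generator of the direct image of $L_+\otimes L_-^{-1}$.

We apply MacPherson's graph construction. Multiply both maps by a parameter $y\in\CC^*\subset\PP^1$. Their graphs define a meromorphic map from $\mathcal Y\times\PP^1$ to the product of the Grassmann bundles of $L_-\oplus L_+$ and $T_-\oplus T_+$. On a resolution of this map, the tautological bundles inherit smooth metrics. Let $\widetilde\varphi$ be their characteristic form $\varphi_j$.

By the description of Bott--Chern classes through deformations over $\PP^1$ \cite[I, \S1]{BGS}, the direct image of the current $\widetilde\varphi\log|y|^2$ agrees, up to sign, with $F$ on the punctured disc. Its $dd^c$ is the direct image of $\widetilde\varphi\wedge\delta_{\dv y}$, which is a measure. This measure is the sum of a smooth form and a multiple of the Dirac mass at the origin. The required bound follows.
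\end{proof}

\begin{definition}\label{def:jump}
The \emph{jump} at $p$ is the polynomial $J_p(v)=\int_{S_p}C(v)$, where $S_p$ is the boundary of a small ball around $p$.
\end{definition}

\begin{remark}\label{rem:jump}
The jump is a topological invariant. Replace $S_p$ by the boundary of a cylinder with faces at $t=t_\pm$. Then $eJ_p(v)$ is the characteristic number $\varphi_j$ of the closed manifold obtained by gluing $\cX_+$ and $-\cX_-$ along their boundaries, after the base change of degree $e$. In other words, it is the amount by which this Chern number changes from $\cX_-$ to $\cX_+$.
\end{remark}

We denote by $r_p$ the distance to $p$.

\begin{lemma}\label{lem:pole}
There are numbers $\beta_{p,m}$ such that $G_m+\beta_{p,m}e^{-mr_p}/\sinh r_p$ is smooth at $p$. They are determined by
\begin{equation}\label{eq:beta}
J_p(v)=\sum_m\beta_{p,m}Z_m(v,p).
\end{equation}
\end{lemma}
\begin{proof}
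For a solution $u$ of $\Delta u=(m^2-1)u$ near $p$, let $M_m(u)$ be the flux of $u\nabla G_m-G_m\nabla u$ through $S_p$. It does not depend on the radius. Let $\chi$ be a holomorphic function of $z$. By \eqref{eq:C}, the form
\begin{displaymath}
\chi C+\Phi\,dt\wedge d^c\chi=\frac1{4\pi}\,\iota_{\chi W-\Phi\nabla\chi}\vol
\end{displaymath}
is closed. We integrate it over the boundary of the cylinder $\{|z|\le\rho\}\times[t_-,t_+]$ and let $\rho\to0$. The faces contribute nothing in the limit. The side contributes $\oint(\chi\,d^cF-F\,d^c\chi)$, which tends to $A\chi(0)$ by Lemma \ref{lem:log}. The constants $c_m$ only add a smooth divergence-free field. So Theorem \ref{thm:mono} and \eqref{eq:eigen} give
\begin{equation}\label{eq:moments}
\sum_mM_m(z^kZ_m)=0,\qquad k\ge1 .
\end{equation}
Here we take for $z$ a coordinate that identifies $D$ with the unit disc. By homogeneity and continuity, \eqref{eq:moments} holds for every positive $v\in U_\RR$. In particular it survives the rotations about $p$.

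Integrating over $\SO(3)$ against a character, we may thus replace $z^kZ_m$ in \eqref{eq:moments} by its component along the spherical harmonics of degree $k$. This component is determined by its leading Taylor term at $p$, which is $Z_m(v,p)(dz)^k$. Let $M_{m,k}$ be the functional that $M_m$ induces on harmonic polynomials of degree $k$. Then
\begin{displaymath}
\sum_mZ_m(v,p)\,M_{m,k}\big((dz)^k\big)=0 .
\end{displaymath}
Let $v$ vary while the direction of $w$ at $p$ stays fixed. The covector $dz$ changes only by a scalar, and the functions $Z_m(v,p)$ are linearly independent. So each $M_{m,k}((dz)^k)$ vanishes. As the direction varies, the $(dz)^k$ span the harmonic polynomials of degree $k$. Hence $M_{m,k}=0$ for $k\ge1$, and $M_m(u)$ is a multiple of $u(p)$.

The first assertion now follows from Green's formula on a punctured ball, with the fundamental solution $e^{-mr}/4\pi\sinh r$. We get $M_m(u)=4\pi\beta_{p,m}u(p)$, and taking $u=Z_m$ gives \eqref{eq:beta}.
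\end{proof}

\begin{theorem}\label{thm:curv}
Let $v\in\Lambda$ be positive, let $U$ be an admissible subspace containing $v$, and let $j$ be odd with $3\le j\le2n+1$. Define $\beta_{p,m}$ by \eqref{eq:beta}. Then, on $D_{U,v}\cap\cD_v^\circ$,
\begin{displaymath}
\gamma_j=\frac{q(v)^{j/2}}{4\pi}\sum_{p}\ \sum_{m=2,4,\dots,j+1}m\,\beta_{p,m}\,\frac{e^{-mr_p}}{\sinh r_p}\;dA ,
\end{displaymath}
where $p$ runs over the poles in $\HH$. The series converges absolutely. These restrictions determine $\gamma_j$ and, by \eqref{eq:BGS}, the curvature of the Quillen metric on $\lambda_a$.
\end{theorem}
\begin{proof}
The poles form finitely many orbits under $\Gamma_U$, and a ball of radius $R$ contains $O(e^{2R})$ of them. Since $m\ge2$, the series $\sum_p\beta_{p,m}e^{-mr_p}/\sinh r_p$ converges absolutely. By Lemma \ref{lem:pole}, its sum with $G_m$ is a smooth solution of $\Delta u=(m^2-1)u$ on the compact manifold $\Gamma_U\backslash\HH$. This solution vanishes by the maximum principle.

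On $D$ we have $Z_m=0$ and $\partial_tZ_m=m\,q(v)^{j/2}$. The formula now follows from Theorem \ref{thm:mono}. The last assertion is Lemma \ref{lem:dense}~(2).
\end{proof}

For K3 surfaces the jumps are easy to compute. Let $\mathcal R_U$ be the set of roots $\delta$ with $\delta_U=-\nu_\delta\,p_\delta$, where $p_\delta\in\HH$ and $\nu_\delta>0$. Let $r_\delta$ be the distance to $p_\delta$, and put
\begin{equation}\label{eq:S}
\mathcal S(x)=\sum_{\delta\in\mathcal R_U}\frac{2\nu_\delta^3\,e^{-4r_\delta}+(\nu_\delta-2\nu_\delta^3)\,e^{-2r_\delta}}{\sinh r_\delta}.
\end{equation}

\begin{corollary}\label{cor:K3}
If $M$ is a K3 surface, then $\gamma_3=-\dfrac{q(v)^{3/2}}{96\pi}\,\mathcal S\,dA$ on $D_{U,v}\cap\cD_v^\circ$.
\end{corollary}
\begin{proof}
Here $6\varphi_3=c^3-\frac18q(v)\,c\,c_2$. We claim that
\begin{equation}\label{eq:K3jump}
6J_p(v)=\sum_{p_\delta=p}\Big((v,\delta)^3+\tfrac14q(v)(v,\delta)\Big).
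\end{equation}

Assume first that there is only one root $\delta$ in the sum. Since $\partial_t(\delta,\kappa)=(\delta,x)>0$, it is the class of a smooth rational curve in the central fiber of $\cX_+$. The disc $D$ is transverse to $\delta^\perp$. So this curve has normal bundle $\mathcal O(-1)^2$, and $\cX_-$ is its Atiyah flop \cite{BR}. By excision, the number in Remark \ref{rem:jump} is given by the usual formulas for this flop. If $L_+$ has degree $l$ on the curve, they read
\begin{displaymath}
L_+^3-L_-^3=l^3,\qquad L_+c_2(T_+)-L_-c_2(T_-)=-2l .
\end{displaymath}
This proves \eqref{eq:K3jump} in this case.

In general, move $U$ by a general rational isometry close to the identity. The planes orthogonal to two independent roots have codimension six, so $p$ splits into poles of the kind just treated, one for each $\delta$. The integral of $C$ over a sphere that surrounds them is the sum of their jumps. It is also a characteristic number of the bundle of K3 surfaces over this sphere, and so it is unchanged by the motion. This proves \eqref{eq:K3jump}.

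Finally $(v,\delta)=-\nu_\delta\,q(v)^{1/2}\sinh t_p$, and $8\sinh^3t\cosh t=\sinh4t-2\sinh2t$. Hence $\delta$ contributes $-\nu_\delta^3/48$ to $\beta_{p,4}$ and $-(\nu_\delta-2\nu_\delta^3)/48$ to $\beta_{p,2}$. We conclude by Theorem \ref{thm:curv}.
\end{proof}

\section{Theta lifts and the Kronecker limit formula}\label{sec:theta}

From now on $M$ is a K3 surface. We first recognize the series $\mathcal S$ as a theta lift. We then use a mock modular form to produce a potential for $\gamma_3$ on the whole period domain.

Let $\tau$ be a point of the upper half-plane, $y=\operatorname{Im}\tau$ and $\ee(\tau)=e^{2\pi i\tau}$. Let $d\mu$ be the invariant measure and $\cF_Y$ the standard fundamental domain cut at $y=Y$. On forms of weight $k$ we use the operators
\begin{displaymath}
\sL=-2iy^2\partial_{\bar\tau},\qquad\sR=2i\partial_\tau+k/y,\qquad\sL\sR=\sR\sL-k .
\end{displaymath}
We put $E_2=1-24\ee(\tau)-\cdots$ and $\widehat E_2=E_2-3/\pi y$. The brackets $\langle\,,\rangle$ denote the bilinear pairing between forms for dual Weil representations. All the theta series below are modular by \cite[Thm.~4.1]{Bo}.

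\medskip
\noindent\textbf{The lift to hyperbolic space.} Let $U$ be admissible and $x\in\HH^\circ$. For $\ell\in\Lambda$ put $A=(\ell,x)$, and let $\rho^2=A^2+q(\ell_U)$ be the square of its projection to $P_x$. The series
\begin{displaymath}
\Theta_x=y^{3/2}\sum_{\ell\in\Lambda}\Big(A^2-\frac1{4\pi y}\Big)e^{-2\pi y\rho^2}\,\ee\big(-q(\ell)\tau/2\big)
\end{displaymath}
has weight $10$. We put $\cI(x)=\lim_{Y\to\infty}\int_{\cF_Y}\Theta_x\,\widehat E_2\,\eta^{-24}\,d\mu$.

\begin{proposition}\label{prop:lift}
The equality $\cI=\sqrt2\,\mathcal S$ holds on $\HH^\circ$.
\end{proposition}
\begin{proof}
Splitting $\ell$ along $U$ and $U^\perp$ gives $\Theta_x=\langle\Theta^U,\vartheta\rangle$. Here $\Theta^U$ is the analogous vector-valued series for $U$, of weight $1$, and $\vartheta$ is the holomorphic theta series of $U^\perp$, of weight $9$. Write
\begin{displaymath}
\vartheta\widehat E_2\eta^{-24}=f_2+f_4,\qquad f_4=\frac1\pi\sR(\vartheta\eta^{-24}).
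\end{displaymath}
The terms in $1/y$ cancel in $f_2$, so $f_2$ is holomorphic. Also $\sR\sL f_4=3f_4$. Let $\cI_m$ be the integral of $\langle\Theta^U,f_m\rangle$, so that $\cI=\cI_2+\cI_4$.

A term of $\Theta^U$ has the form $y^{1/2}k(\sqrt yA)\,e^{-2\pi yq}\,\ee(-q\tau/2)$, where $q=q(\ell_U)$ and $k(u)=(u^2-1/4\pi)e^{-2\pi u^2}$. On functions of $A$ the Laplacian of $\HH$ is $(A^2+q)\partial_A^2+3A\partial_A$. From the equation $k''+4\pi uk'+12\pi k=0$ one gets, term by term,
\begin{displaymath}
\Delta\Theta^U=(4\sL\sR+3)\Theta^U .
\end{displaymath}
We integrate by parts twice. In the boundary terms at $y=Y$, the vector $\ell_U=0$ contributes $O(Y^{-1/2})$ and the others decay exponentially. So $\Delta\cI_m$ is the integral of $\langle\Theta^U,(4\sR\sL+3)f_m\rangle$. This means that $\Delta\cI_m=(m^2-1)\cI_m$.

Singularities come only from the terms of $f_m$ with negative exponent. These arise from the term $\ee(-\tau)$ of $\eta^{-24}$, hence from the roots $\pm\delta$ with $\delta\in\mathcal R_U$. The exponent is $-\nu_\delta^2/2$. Up to $O(1/y)$, each such root contributes $2\nu_\delta^2$ to the coefficient of $f_4$ and $1-2\nu_\delta^2$ to that of $f_2$. For it $|A|=\nu_\delta\cosh r_\delta$ and $\rho=\nu_\delta\sinh r_\delta$, so
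\begin{displaymath}
\int_1^\infty A^2e^{-2\pi y\rho^2}y^{-1/2}\,dy=\frac{\nu_\delta}{\sqrt2\,r_\delta}+O(1).
\end{displaymath}
The terms with lower powers of $y$ are bounded. Counting both signs, we see that $\cI_m$ differs by a bounded function from the part of $\sqrt2\,\mathcal S$ that involves $e^{-mr_\delta}$. The difference extends to a smooth solution of $\Delta u=(m^2-1)u$ on $\Gamma_U\backslash\HH$, and so it vanishes.
\end{proof}

\medskip
\noindent\textbf{The lift to the period domain.} Fix a primitive $v\in\Lambda$ with $q(v)=2d>0$, and write $\cD=\cD_v$. The complement of $\cD^\circ$ is the union of the \emph{walls} $\delta^\perp$, for the roots $\delta$ orthogonal to $v$. Let $\Gamma$ be the group of isometries of $\Lambda$ that fix $v$ and the orientation of positive three-planes. Then $\Gamma\backslash\cD^\circ$ is the moduli space of polarized K3 surfaces of degree $2d$, and $\lambda_a$ and $\cK$ are equivariant hermitian line bundles on $\cD^\circ$.

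For $r\in\ZZ/2d$ let $\Lambda_r$ be the set of $\ell\in v^\perp$ with $\ell+rv/2d\in\Lambda$, and let $\ell_z$ be the projection of $\ell$ to the plane $z\in\cD$. Put
\begin{displaymath}
\Theta_r(\tau,z)=y\sum_{\ell\in\Lambda_r}e^{-2\pi yq(\ell_z)}\,\ee\big(-q(\ell)\tau/2\big),
\qquad\theta_r(\tau)=\sum_{i\equiv r\,(2d)}\ee(i^2\tau/4d).
\end{displaymath}
These vector-valued forms have weights $17/2$ and $1/2$. By \cite[Thm.~1.1]{LS} there is a harmonic Maass form $\cG=(\cG_r)$ of weight $3/2$, whose holomorphic part has rational coefficients, such that
\begin{equation}\label{eq:shadow}
\sL\cG=-\frac{\sqrt d}{8\pi}\,\sqrt y\;\overline\theta .
\end{equation}

\begin{definition}\label{def:f}
Let $g$ be any weakly holomorphic form of weight $-17/2$, with rational coefficients, for the same representation as $\cG$; one may take $g=0$. With $\cG'=\frac1{2\pi i}\partial_\tau\cG$, put
\begin{displaymath}
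f=\frac{E_2\cG-8\cG'}{\eta^{24}}+g .
\end{displaymath}
Let $f^+$ be obtained by replacing $\cG$ by its holomorphic part. For $\ell\in\Lambda_r$ let $c(\ell)$ be the coefficient of $\ee(q(\ell)\tau/2)$ in $f_r^+$. We define
\begin{displaymath}
Z(f)=\sum_{q(\ell)<0}c(\ell)\,\ell^\perp,\qquad
\Psi_f(z)=\lim_{Y\to\infty}\Big(\int_{\cF_Y}\langle\Theta,f\rangle\,d\mu-c(0)\log Y\Big).
\end{displaymath}
\end{definition}

The numerator equals $\widehat E_2\cG+\frac2\pi\sR\cG$, so $f$ is modular of weight $-17/2$. Since $\sL\widehat E_2=3/\pi$ and $\sL\sR\cG=-\frac32\cG$, we have
\begin{equation}\label{eq:Lf}
\sL f=-\frac{\sqrt d}{8\pi}\,\sqrt y\;\overline\theta\,\widehat E_2\,\eta^{-24}.
\end{equation}

The singularities of $\Psi_f$ are found as in \cite[\S6]{Bo}. A vector $\ell\ne0$ contributes $c(\ell)\int_1^\infty e^{-2\pi yq(\ell_z)}dy/y$ through $f^+$. By \eqref{eq:shadow}, the Fourier coefficients of the non-holomorphic part of $\cG$ decay exponentially in $y$, except for one multiple of $y^{-1/2}$. That term gives a bounded contribution, which is smooth outside the walls. Let $\cD'\subset\cD^\circ$ be the complement of the $\ell^\perp$ with $c(\ell)\ne0$. Then $\Psi_f$ is $\Gamma$-invariant and smooth on $\cD'$, and near any $z_0\in\cD$
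\begin{equation}\label{eq:sing}
\Psi_f(z)=-\sum_{0\ne\ell\perp z_0}c(\ell)\log q(\ell_z)+O(1).
\end{equation}

\begin{proposition}\label{prop:pot}
On $\cD'$ we have $\gamma_3=\dfrac d{12}\big(dd^c\Psi_f-c(0)\,c_1(\cK)\big)$.
\end{proposition}
\begin{proof}
Both sides are closed. By Lemma \ref{lem:dense} it is enough to compare them on a disc $D=D_{U,v}$. For $x\in D$, let $\Theta^{(2)}$ be obtained from $\Theta$ by inserting the factor $A^2-1/4\pi y$, where $A=(\ell,x)$. It has weight $21/2$, and $\langle\Theta^{(2)},\sqrt y\,\overline\theta\rangle=\Theta_x$.

Along $D$ the difference $q(\ell_z)-A^2$ is constant, and the Laplacian $\Delta_D$ acts on functions of $A$ as $q(\ell_z)\partial_A^2+2A\partial_A$. This gives, term by term, $\Delta_D\Theta=-8\pi\sL\Theta^{(2)}$. The constant Fourier coefficient of $\langle\Theta^{(2)},f\rangle$ tends to $-c(0)/4\pi$ as $y\to\infty$. So Stokes' theorem and \eqref{eq:Lf} give
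\begin{displaymath}
\Delta_D\Psi_f=2c(0)+8\pi\lim_{Y\to\infty}\int_{\cF_Y}\langle\Theta^{(2)},\sL f\rangle\,d\mu=2c(0)-\sqrt d\;\cI .
\end{displaymath}
On $D$ we have $dd^cu=\Delta_Du\,dA/4\pi$ and $c_1(\cK)=dA/2\pi$. Hence the right side of the statement equals $-d^{3/2}\,\cI\,dA/48\pi$. By Proposition \ref{prop:lift} and Corollary \ref{cor:K3}, so does the left side.
\end{proof}

\medskip
\noindent\textbf{The limit formula.} Near a general point of a wall, the family over $\cD^\circ$ extends to a smooth family on which $L$ is nef. This extends $\lambda_a$, and we use this extension to measure orders along the wall.

\begin{theorem}\label{thm:main}
Let $d\ge1$, let $a$ be balanced, and let $f$ be as in Definition \ref{def:f}. Put
\begin{displaymath}
b=\frac d{12}\sum_ka_kk^3,\qquad k_0=b\,c(0)+\frac12\sum_ka_k(dk^2+2).
\end{displaymath}
Give $\lambda_a$ the Quillen metric of the Ricci-flat metrics. Then there are an integer $N\ge1$ and a $\Gamma$-invariant meromorphic section $\sigma$ of $\lambda_a^N\otimes\cK^{Nk_0}$ on $\cD^\circ$ such that
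\begin{displaymath}
\log\|\sigma\|^2=-Nb\,\Psi_f .
\end{displaymath}
The section $\sigma$ is meromorphic along the walls, and $\dv\sigma=Nb\,Z(f)$ on $\cD$. This divisor determines $\sigma$ up to a constant factor.
\end{theorem}
\begin{proof}
Replacing $a$ by a multiple, we may assume that $k_0$ and $bZ(f)$ are integral. Let $e$ and $\Omega$ be local generators of $\lambda_a$ and $\cK$, and let $\zeta$ be a local equation of $bZ(f)$. By \eqref{eq:BGS} and Proposition \ref{prop:pot}, the function
\begin{displaymath}
u=\log\|e\|_Q^2+k_0\log\|\Omega\|^2+b\Psi_f+\log|\zeta|^2
\end{displaymath}
is pluriharmonic on $\cD'$. By \eqref{eq:sing} it is locally bounded on $\cD^\circ$.

We claim that it is also bounded near a general point $z_0$ of a wall $\delta^\perp$. Choose a real direction $x_0$ at $z_0$ that is neither orthogonal nor proportional to $\delta$. By Lemma \ref{lem:dense}, a dense set of points near $z_0$ lie on discs $D_{U,v}$ whose direction is close to $x_0$. Each of these discs crosses the wall at a pole $p$ with $t_p=0$, and the extended family restricts to one of the families $\cX_\pm$ of Section \ref{sec:flop}.

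This family is projective. Indeed $\delta\notin U$, so some class in $\Lambda\cap U^\perp$ is positive on the rational curve; adding a large multiple of $v$ makes it ample. Hence the Quillen norm of $e$ for the metrics at $t=t_\pm$ is smooth \cite[I, Thm.~0.1]{BGS}. On the fibers $c_1(T)=0$ and $\operatorname{tr}B_T=0$. Since $a$ is balanced, the anomaly formula reduces to
\begin{displaymath}
\partial_t\log\|e\|_Q^2=\Big(\sum_ka_kk^3\Big)\Phi(v),\qquad j=3 .
\end{displaymath}
Now $Z_m=O(|t|)$, while $G_m=O(1/r_p)$ by Lemma \ref{lem:pole}, and $r_p\ge|t|$. So $\Phi$ is bounded, and $\log\|e\|_Q$ is bounded at $t=0$. By \eqref{eq:sing}, $u$ is bounded on our disc near $p$, hence harmonic there. By the maximum principle it is bounded by its values on a circle of fixed radius around $p$. These circles stay in a compact subset of $\cD'$. The claim follows by density.

Thus $u$ extends to a pluriharmonic function outside a subset of codimension two, and locally $u=\log|F|^2$ with $F$ holomorphic and invertible. The local sections $\zeta F^{-1}e\otimes\Omega^{k_0}$ have logarithmic norm $-b\Psi_f$. They therefore agree up to constants of modulus one. Since $\cD$ minus an analytic subset of codimension two is simply connected, they glue to a global section. The group $\Gamma$ acts on it by a unitary character. This character has finite order, because $\Gamma$ is a lattice in $\mathrm O(2,19)$ and has property (T). A power of the section is the required $\sigma$.

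The quotient of two invariant sections with the same divisor extends to a $\Gamma$-invariant holomorphic function on $\cD$. It is constant by the Koecher principle.
\end{proof}

\begin{remark}
By Corollary \ref{cor:K3} the form $\gamma_3$ is unbounded near the walls. So, for $b\neq0$, the Quillen metric is not the Petersson metric of a holomorphic automorphic form, and the mock modular form cannot be dispensed with.
\end{remark}

\begin{remark}
The form $6\gamma_3$ represents the class $\pi_*(c_1(L)^3)-\frac d4\pi_*(c_1(L)c_2(T))$. It is known that this class is a combination of Noether--Lefschetz divisors \cite{PY}. Theorem \ref{thm:main} gives the closed expression $\frac d2\big(Z(f)-c(0)\,c_1(\cK)\big)$ for it, in every degree.
\end{remark}

\begin{example}\label{exm:sextic}
Let $d=1$, so that $X$ is a double plane branched along a smooth sextic. We take for $\cG$ Zagier's Eisenstein series \cite{Za}. Its holomorphic part is $\sum H(i)\ee(i\tau/4)$, with $H$ the Hurwitz class number, and its components begin with
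\begin{displaymath}
-\tfrac1{12}+\tfrac12\ee(\tau)+\cdots,\qquad\tfrac13\ee(3\tau/4)+\cdots .
\end{displaymath}
We take $g=\theta_{E_7}/12\eta^{24}$, where the theta series of $E_7$ has components $1+126\ee(\tau)+\cdots$ and $56\ee(3\tau/4)+\cdots$. This choice cancels the term $\ee(-\tau)$, and
\begin{displaymath}
f_0^+=9+O(\ee(\tau)),\qquad f_1^+=3\ee(-\tau/4)+O(\ee(3\tau/4)).
\end{displaymath}
The sequence $(a_1,a_2)=(-4,1)$ is balanced, and it gives $b=1/3$ and $k_0=0$. The divisor $Z(f)$ is supported on the unigonal walls, which form a single orbit.

Let $x_0,x_1,x_2$ be a basis of $H^0(X,L)$. The determinant of the map $\mathrm{Sym}^2H^0(L)\to H^0(L^2)$ is an invariant section $\sigma_0$ of $\lambda_a$ that vanishes only on the unigonal walls. Hence $\sigma/\sigma_0^N$ or its inverse is holomorphic, and so it is constant. We conclude that, for the Ricci-flat metric,
\begin{displaymath}
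\mathrm T(L^2)-4\,\mathrm T(L)+\log\frac{\det\big(\langle x_ix_j,x_kx_l\rangle_{L^2}\big)_{i\le j,\;k\le l}}{\det\big(\langle x_i,x_j\rangle_{L^2}\big)^4}
=-\frac13\,\Psi_f(z)+\text{constant},
\end{displaymath}
where $z$ is the period of $X$ and the constant does not depend on $X$. The equality $k_0=0$ came from the Fourier coefficients, and it agrees with the weight of $\sigma_0$. This is an independent check of the constants in Theorem \ref{thm:main}.
\end{example}

\end{document}
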